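\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\m}{\mathfrak m}
\newcommand{\ph}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Multi-time asymptotics and Liouville quantum gravity for circular $\beta$-ensembles and classical orthogonal ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider multiplicative eigenvalue statistics taken at several times along stationary Dyson Brownian motion, for the circular $\beta$-ensemble with any $\beta>0$ and for the orthogonal and symplectic groups. For symbols with Fisher-Hartwig singularities, we show that their joint average factorizes into one-time averages and an explicit interaction. It follows that powers of the characteristic polynomial converge to the Liouville quantum gravity measure on a cylinder or a strip, in the entire subcritical phase. We also find the sharp constant in the global rigidity of the eigenvalue paths. Multi-time asymptotics of this kind were known for unitarily invariant dynamics, where they rest on a determinantal structure. We use the spectrum of the generator instead.
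\end{abstract}

\section{Introduction}

For $\beta>0$, the circular $\beta$-ensemble (C$\beta$E) consists of $n$ angles $\theta_1,\dots,\theta_n\in\mathbb T=\mathbb R/2\pi\mathbb Z$ with density proportional to
\begin{equation}\label{CbE}
\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^\beta .
\end{equation}
The values $\beta=1,2,4$ give the COE, CUE and CSE. A Haar distributed orthogonal or symplectic matrix has $n$ free eigenangles in $[0,\pi]$, with density proportional to
\begin{equation}\label{Orth}
\prod_{j<k}(\cos\theta_j-\cos\theta_k)^2\prod_j|1-e^{i\theta_j}|^{b_+}|1+e^{i\theta_j}|^{b_-}.
\end{equation}
Here $(b_+,b_-)$ equals $(0,0)$ for $\mathbb O^+_{2n}$, $(2,2)$ for $\mathbb O^-_{2n+2}$ and $\mathbb Sp_{2n}$, $(2,0)$ for $\mathbb O^+_{2n+1}$, and $(0,2)$ for $\mathbb O^-_{2n+1}$.

We call \eqref{CbE} the \emph{circular case} and \eqref{Orth} the \emph{orthogonal case}. In the first we put $N=n$ and $x_j=\theta_j$. In the second we put $\beta=2$ and $N=2n$, and we let $x_1,\dots,x_N$ be the angles $\pm\theta_j$. In both, $\mu$ is the law of the unordered configuration, $\varpi$ is its density, and
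\[
\Tr f=\sum_{j=1}^Nf(x_j),\qquad p_k=\sum_{j=1}^Ne^{ikx_j}.
\]

Each ensemble is the reversible measure of a Dyson Brownian motion \cite{Dyson}, with generator
\begin{equation}\label{gen}
\mathcal L=\frac{2}{\beta N}\sum_{j=1}^n\left(\partial_{\theta_j}^2+(\partial_{\theta_j}\log\varpi)\,\partial_{\theta_j}\right).
\end{equation}
In the circular case this is the process
\[
d\theta_j=\frac{2}{\sqrt{\beta N}}\,dB_j+\frac1N\sum_{k\ne j}\cot\frac{\theta_j-\theta_k}{2}\,dt,
\]
which is well posed for every $\beta>0$ \cite{CL}. In the orthogonal case it describes the eigenangles of Brownian motion on the group, up to a constant change of speed. We run the process in equilibrium for $t\in\mathbb R$, and write $\Tr_tf$ for the value of $\Tr f$ at time $t$. The subject of this paper is the large $N$ behavior of
\begin{equation}\label{avg}
\E\prod_{j=1}^re^{\Tr_{t_j}h_j},\qquad t_1<\dots<t_r,
\end{equation}
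when the symbols $e^{h_j}$ have root and jump singularities.

\paragraph{Loss of memory.}
Our starting point is that, after a short time, the dynamics remember only a few traces. Let $\F_D$ be the $\sigma$-algebra generated by $p_1,\dots,p_D$ and by the determinant $\prod_je^{ix_j}$, which is constant in the orthogonal case.

\begin{proposition}\label{prop:memory}
For all $N,D\ge1$, $\tau>0$ and $F\in L^2(\mu)$,
\[
\left\|e^{\tau\mathcal L}F-\E[e^{\tau\mathcal L}F\mid\F_D]\right\|_2\le e^{-\tau D/2}\|F\|_2 .
\]
\end{proposition}

A singular factor in \eqref{avg} is therefore seen from the other times only through its conditional expectation given $\F_D$. We will show that this conditional expectation is close to a multiplicative statistic with a \emph{smooth} symbol. For smooth symbols, \eqref{avg} can be evaluated by It\^o's formula.

\paragraph{Asymptotics at one time and at several times.}
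For $r=1$ and $\beta=2$, \eqref{avg} is a Toeplitz or Toeplitz+Hankel determinant. Its Fisher-Hartwig asymptotics were obtained in \cite{Widom,Ehrhardt,DIK}. Claeys, Glesner, Minakov and Yang \cite{CGMY} made them uniform in the positions of the singularities in the orthogonal case. They deduced an upper bound for global rigidity and pointed out that its sharpness is tied to Gaussian multiplicative chaos. At a fixed time, convergence of the characteristic polynomial to such a chaos was proved for the CUE in \cite{Webb,NSW}, for the orthogonal and symplectic groups in part of the subcritical phase in \cite{FK}, and for the C$\beta$E in \cite{LN}. Fisher-Hartwig asymptotics for the C$\beta$E with root singularities were recently established in \cite{CMNN}.

With time as a second coordinate, the limiting field is the two-dimensional Gaussian free field, as Spohn \cite{Spohn} showed for all $\beta$. Its exponential is the Liouville quantum gravity (LQG) measure. Bourgade and Falconet \cite{BF} proved multi-time Fisher-Hartwig asymptotics and convergence to LQG for Brownian motion on the unitary group, and Keles \cite{Keles} treated the Hermitian analogue. Both works control the singularities through the determinantal structure of the space-time process. To our knowledge, neither the asymptotics of \eqref{avg} with singularities at several times nor the convergence to LQG was known for any $\beta\ne2$, or for the orthogonal and symplectic groups. We prove both here.

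\paragraph{Outline.}
Section \ref{sec:results} contains our results, and Section \ref{sec:memory} the proof of Proposition \ref{prop:memory}. Smooth symbols are treated in Section \ref{sec:smooth}. In Section \ref{sec:FH} we condition singular symbols on the first traces and prove Theorem \ref{thm:FH}. Theorems \ref{thm:LQG} and \ref{thm:rig} are proved in Section \ref{sec:LQG}.

\section{Statement of results}\label{sec:results}

\subsection{Symbols with Fisher-Hartwig singularities}

We write $\langle f\rangle$ for the mean of $f$ on $\mathbb T$, $f_k$ for its Fourier coefficients, and $f_{\le D}=\sum_{|k|\le D}f_ke^{ikx}$. For $\Re\zeta\ge0$ and $0<x<2\pi$, let
\[
\ell_\zeta(x)=\Re\left(\zeta\log(1-e^{ix})\right)=\Re\zeta\,\log\left(2\sin\tfrac x2\right)-\Im\zeta\,\tfrac{x-\pi}2 .
\]
We consider symbols $e^h$ with
\begin{equation}\label{symbol}
h=V+\ell,\qquad \ell(x)=\sum_{i=1}^m\ell_{\zeta_i}(x-\ph_i),
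\end{equation}
where $V$ is real analytic on $\mathbb T$ with $\langle V\rangle=0$. The points $\ph_i$ are distinct, and in the orthogonal case they lie in $(0,\pi)$. Thus $\Re\zeta_i$ is the order of the root at $\ph_i$, and $\Im\zeta_i$ determines the jump.

Put $Z_N(\ell)=\E e^{\Tr\ell}$. We say that $\ell$ is \emph{regular} if
\begin{equation}\label{regular}
Z_N(\ell)=z(\ph_1,\dots,\ph_m)\,N^{\sum_i|\zeta_i|^2/(2\beta)}(1+o(1))
\end{equation}
locally uniformly in the $\ph_i$, with $z$ continuous and positive. This concerns one time only, and it is known in the following cases.
\begin{itemize}
\item In the orthogonal case, every $\ell$ is regular. This is \cite[Theorem 2.1]{CGMY} together with the Toeplitz asymptotics of \cite{Ehrhardt,DIK} recalled there, and $z$ is explicit.
\item In the circular case with $\beta=2$, every $\ell$ is regular \cite{Ehrhardt,DIK}.
\item In the circular case with any $\beta>0$, every $\ell$ with $m=1$ is regular. Indeed, the Morris integral \cite[Chapter 4]{Forrester} gives
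\begin{equation}\label{Morris}
Z_N(\ell_\zeta)=\prod_{j=0}^{N-1}\frac{\Gamma(1+\beta j/2)\,\Gamma(1+\beta j/2+\Re\zeta)}{|\Gamma(1+\beta j/2+\zeta/2)|^2}.
\end{equation}
\end{itemize}

In the orthogonal case $\Tr f$ depends only on the even part of $f$, and we always replace test functions by their even parts. Let $\beta_*=\beta$ in the circular case and $\beta_*=1$ in the orthogonal case. For functions of mean zero, define
\[
\C_\tau(f,g)=\frac2{\beta_*}\sum_{k\in\mathbb Z}|k|e^{-|k|\tau}f_kg_{-k},\qquad
\m(f)=\begin{cases}0&\text{(circular)},\\[2pt] \frac{1-b_+}2f(0)+\frac{1-b_-}2f(\pi)&\text{(orthogonal)}.\end{cases}
\]

\begin{theorem}\label{thm:FH}
Let $h_j=V_j+\ell_j$, $j=1,\dots,r$, be of the form \eqref{symbol} with each $\ell_j$ regular. Let $t_1<\dots<t_r$ and $\tau=\min\{1,t_2-t_1,\dots,t_r-t_{r-1}\}$. As $N\to\infty$ with $\log(1/\tau)=o(\log N)$,
\begin{equation}\label{main}
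\E\prod_{j=1}^re^{\Tr_{t_j}h_j}=\prod_{j=1}^rZ_N(\ell_j)\,e^{\m(V_j)+\frac12\C_0(V_j,V_j)+\C_0(V_j,\ell_j)}\prod_{j<k}e^{\C_{t_k-t_j}(h_j,h_k)}\,(1+o(1)),
\end{equation}
locally uniformly in the positions of the singularities. In the circular case with at most one singular point at each time, there is $c=c(\beta)>0$ such that \eqref{main} holds for all $\tau\ge N^{-c}$, with error $O(N^{-c})$.
\end{theorem}

The interaction of two singularities is
\begin{equation}\label{inter}
\begin{aligned}
\C_\tau\big(\ell_\zeta(\cdot-\ph),\ell_{\zeta'}(\cdot-\ph')\big)={}&-\frac1\beta\Re\left[\zeta\overline{\zeta'}\log\left(1-e^{-\tau-i(\ph-\ph')}\right)\right]\\
&-\frac12\Re\left[\zeta\zeta'\log\left(1-e^{-\tau-i(\ph+\ph')}\right)\right],
\end{aligned}
\end{equation}
where the second line is present only in the orthogonal case. For example, let
\[
\Lambda_t(\ph)=\prod_{j=1}^N\left(1-e^{i(x_j(t)-\ph)}\right)
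\]
be the characteristic polynomial. In the circular case, for every $\beta>0$, all $s_j\ge0$ and distinct times $t_j$,
\[
\E\prod_{j=1}^r|\Lambda_{t_j}(\ph_j)|^{s_j}=\prod_{j=1}^rZ_N(\ell_{s_j})\prod_{j<k}\left|1-e^{-|t_j-t_k|+i(\ph_j-\ph_k)}\right|^{-s_js_k/\beta}\left(1+O(N^{-c})\right).
\]

\begin{remark}
For the unitary group, \cite{BF} allows root singularities at all mesoscopic space-time distances. Theorem \ref{thm:FH} covers a smaller range of time differences, and for $\beta\neq2$ it takes \eqref{regular} as an input when several singularities occur at the same time (see \cite{CMNN} for that one-time problem). The next two theorems are unconditional.
\end{remark}

\subsection{Liouville quantum gravity}

Let $\Omega=\mathbb R\times\mathbb T$ in the circular case and $\Omega=\mathbb R\times(0,\pi)$ in the orthogonal case. For $z=(t,\ph)\in\Omega$ and $\Re\zeta\ge0$, put
\[
X(z)=\Tr_t\ell_\zeta(\cdot-\ph)=\Re\big(\zeta\log\Lambda_t(\ph)\big),\qquad \varrho_N(dz)=\frac{e^{X(z)}}{\E e^{X(z)}}\,dz .
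\]
Real $\zeta$ gives powers of $|\Lambda_t|$, and imaginary $\zeta$ gives exponentials of the eigenvalue counting function.

To describe the limit, take independent centered stationary Ornstein-Uhlenbeck processes $\mathsf p_k$ with $\E\,\mathsf p_k(t)\overline{\mathsf p_k(s)}=\frac{2k}\beta e^{-k|t-s|}$. They are complex and rotation invariant in the circular case, and real in the orthogonal case. Let
\[
\mathsf X_K(z)=-\sum_{k\le K}\frac1k\Re\left(\zeta\,\mathsf p_k(t)e^{-ik\ph}\right),\qquad \varrho^K(dz)=e^{\mathsf X_K(z)-\frac12\E\mathsf X_K(z)^2}dz .
\]
The limiting field has covariance \eqref{inter} with $\zeta'=\zeta$. This is $\gamma^2\log\frac1{|z-z'|}$ plus a continuous function, where $\gamma=|\zeta|/\sqrt\beta$. In the circular case it is a multiple of the Gaussian free field on the cylinder, with the circle averages removed. On the strip, real and imaginary $\zeta$ correspond to Neumann and Dirichlet boundary conditions.

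For $\gamma<2$, the martingale $\varrho^K(f)$ converges in $L^1$ for each $f\in C_c(\Omega)$. The limit defines the LQG measure $\varrho$, which almost surely charges every non-empty open set \cite{Kahane,Shamov,Ber}. For $\gamma\ge2$ the limit is zero.

\begin{theorem}\label{thm:LQG}
Consider the circular case with any $\beta>0$, or any of the orthogonal cases. If $\Re\zeta\ge0$ and $|\zeta|<2\sqrt\beta$, then $\varrho_N\to\varrho$ in distribution, for the vague topology on $\Omega$.
\end{theorem}

\subsection{Maximum and global rigidity}

\begin{theorem}\label{thm:rig}
The following limits hold in probability. If $|\zeta|=1$, $\Re\zeta\ge0$, and $\Omega_0\subset\Omega$ is compact with non-empty interior, then
\begin{equation}\label{max}
\frac1{\log N}\sup_{z\in\Omega_0}X(z)\to\frac2{\sqrt\beta}.
\end{equation}
For the ordered eigenangles in the orthogonal case,
\[
\frac n{\log n}\sup_{0\le t\le1}\max_{k\le n}\left|\theta_k(t)-\frac{\pi k}n\right|\to\sqrt2 .
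\]
In the circular case, with $\theta_1\le\dots\le\theta_N\le\theta_1+2\pi$ and $\bar\theta$ their average,
\[
\frac N{\log N}\sup_{0\le t\le1}\max_{k\le N}\left|\theta_k(t)-\bar\theta(t)-\frac{(2k-N-1)\pi}N\right|\to\frac4{\sqrt\beta}.
\]
\end{theorem}

\begin{remark}
At a fixed time, \cite{CGMY} gives an upper bound with constant $1$ in the orthogonal case. The constant $\sqrt2$ reflects the second dimension. Results of this type for $\beta=2$ and unitarily invariant dynamics appear in \cite{BF,Keles}.
\end{remark}

\subsection{Possible generalizations}

Jacobi $\beta$-ensembles also have polynomial eigenfunctions, so we expect the same approach to apply to them, with \eqref{regular} as the one-time input. We do not treat the critical case $\gamma=2$, the lower order terms in \eqref{max}, or Theorem \ref{thm:FH} for time differences close to $1/N$.

\section{Proof of Proposition \ref{prop:memory}}\label{sec:memory}

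It suffices to find an orthogonal basis of eigenfunctions of $-\mathcal L$ in which every element with eigenvalue at most $D/2$ is $\F_D$-measurable.

In the circular case we use the Jack polynomials in the variables $e^{i\theta_j}$, indexed by integers $\lambda_1\ge\dots\ge\lambda_N$ of any sign \cite[Chapters 11--12]{Forrester}. They form an orthogonal basis with eigenvalues
\[
E_\lambda=\frac2{\beta N}\sum_i\lambda_i^2+\frac1N\sum_{i<j}(\lambda_i-\lambda_j).
\]
The polynomial indexed by $\lambda$ is a combination of monomial symmetric functions $m_{\lambda'}$, with $\lambda'$ majorized by $\lambda$. Let $q=\lambda_{\lceil N/2\rceil}$. Then
\[
E_\lambda\ge\frac1N\sum_{k=1}^{N-1}k(N-k)(\lambda_k-\lambda_{k+1})\ge\frac12\sum_{k=1}^{N-1}\min\{k,N-k\}(\lambda_k-\lambda_{k+1})=\frac12\sum_i|\lambda_i-q| .
\]
If $E_\lambda\le D/2$, convexity gives $\sum_i|\lambda_i'-q|\le D$ for each $\lambda'$ that occurs. Now $m_{\lambda'}$ is the $q$-th power of the determinant times $m_{\lambda'-q}$. By inclusion-exclusion over coinciding indices, $m_{\lambda'-q}$ is a polynomial in the $p_k$ with $|k|\le D$.

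In the orthogonal case, let $\rho_i=n-i+(b_++b_-)/4$. Let $\chi=\cos$ if $b_+=0$ and $\chi=\sin$ if $b_+=2$. Then $\varpi$ is proportional to $\det(\chi(\rho_i\theta_j))^2$. The ratios
\[
\det\big(\chi((\lambda_i+\rho_i)\theta_j)\big)\big/\det\big(\chi(\rho_i\theta_j)\big),\qquad\lambda_1\ge\dots\ge\lambda_n\ge0,
\]
form an orthogonal basis. Each is a symmetric polynomial of degree $|\lambda|=\sum\lambda_i$ in the $\cos\theta_j$, hence a polynomial in $p_1,\dots,p_{|\lambda|}$. By Chebyshev's sum inequality, its eigenvalue satisfies
\[
\frac1N\sum_i\lambda_i(\lambda_i+2\rho_i)\ge\frac1N\sum_i\lambda_i\big(1+2(n-i)\big)\ge\frac{|\lambda|}2 .
\]
This completes the proof.

\section{Smooth symbols}\label{sec:smooth}

From now on, a quantity is \emph{negligible} if it is $O(N^{-b})$ for every $b$. A random variable is \emph{tame} if each of its $L^q$ norms, $q<\infty$, is bounded by a power of $N$. By H\"older's inequality, a tame variable that is negligible in $L^1$ is negligible in every $L^q$. We use that the mean density of the points $x_j$ is at most $CN$. In the circular case it is constant, and in the orthogonal case the bound follows from the trigonometric form of the correlation kernel.

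\subsection{A local law}

Let $H$ and $|\partial|$ be the Fourier multipliers $i\operatorname{sgn}k$ and $|k|$. Let $v$ be a smooth function on $\mathbb T$, odd in the orthogonal case. The divergence of $\sum_{j\le n}v(\theta_j)\partial_{\theta_j}$ with respect to $\mu$ is
\begin{equation}\label{div}
\dv(v)=\frac{\beta_*}2\big(N\Tr Hv+Q(v)\big)+\Tr\mathcal Kv,
\end{equation}
where
\[
Q(v)=i\sum_{a,b\ge1}\left(v_{a+b}\,p_ap_b-v_{-a-b}\,\overline{p_ap_b}\right),
\]
and where, in the circular and the orthogonal case respectively,
\[
\mathcal Kv=\left(1-\tfrac\beta2\right)v',\qquad \mathcal Kv=\tfrac14v\left((b_+-1)\cot\tfrac x2-(b_--1)\tan\tfrac x2\right).
\]
To check \eqref{div}, differentiate $\log\varpi$ and use
\[
\frac12\sum_{j,k=1}^N(v(x_j)-v(x_k))\cot\frac{x_j-x_k}2=N\Tr Hv+Q(v),
\]
which is elementary for $v=e^{ikx}$. Evaluating on Fourier modes also gives $\frac2{\beta_*}\langle\mathcal KHg\rangle=\m(g)$. For a test function $f$, the drift and quadratic variation of $\Tr_tf$ are
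\begin{equation}\label{Ito}
\mathcal L\Tr f=\frac2{\beta_*N}\dv(f'),\qquad d[\Tr f]_t=\frac4{\beta_*N}\Tr_t(f'^2)\,dt .
\end{equation}

For $|w|<1$ let $S(w)=\sum_{k\ge1}p_kw^k$, and put
\[
\Delta=\sup\left\{y\,|S(e^{-y+i\ph})|:\ 1/N\le y\le1,\ \ph\in\mathbb T\right\}.
\]
The next lemma is a short version, for our ensembles, of the loop equation argument of \cite{BMP}.

\begin{lemma}\label{lem:local}
If $|w|=e^{-y}$ with $1/N\le y\le1$, then $\E e^{cy^2|S(w)|^2}\le C$. Moreover $\E e^{c\Delta^2}\le N^C$.
\end{lemma}

\begin{proof}
Let $s(x)=we^{ix}/(1-we^{ix})$, so that $S=\Tr s$. Take $v=s$ in the circular case and $v(x)=s(x)-s(-x)$ in the orthogonal case. By \eqref{div},
\[
\dv(v)=\tfrac{i\beta}2S(N+S)+\Tr\mathcal Kv .
\]
Put $T=\sum_j|1-we^{ix_j}|^{-2}$ and $P=\Re(N+S)=\frac12\big(N+(1-|w|^2)T\big)$. Then $P\ge N/2$, $T\le CP/y$ and $\E P\le CN$. We have $|\Tr\mathcal Kv|\le CT$. In the orthogonal case this follows from $v=2iw\sin x/((1-we^{ix})(1-we^{-ix}))$. The derivatives of $S$ and $\bar S$ along $v$ are at most $CT/y$.

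Integrate by parts against $|S|^{2q-2}\bar S$, divide by $i$, and take real parts. This gives, for integers $q\ge1$,
\[
\E[P|S|^{2q}]\le\frac Cy\E[P|S|^{2q-1}]+\frac{Cq}{y^2}\E[P|S|^{2q-2}].
\]
Hence $\|yS\|_{2q}\le C\sqrt q$ under the probability measure $P\,d\mu/\E P$. Since $P/\E P\ge c$, the first claim follows. The second follows by summing over a net of polynomial size, because $yS$ is deterministically $N^C$-Lipschitz in $(y,\ph)$.
\end{proof}

Parseval's formula on the line $\Im x=-y$ shows that, for $1/N\le y\le 1$ and real $F$ analytic in $|\Im x|\le y$,
\begin{equation}\label{contour}
|\Tr F-N\langle F\rangle|\le\frac{2\Delta}y\langle|F(\cdot-iy)|\rangle,\qquad |Q(F)|\le\frac{2\Delta^2}{y^2}\langle|F(\cdot-iy)|\rangle .
\end{equation}
Cauchy's estimate gives $|p_k|\le ek\Delta$ for $1\le k\le N$.

\subsection{A multi-time Szeg\H{o} theorem}

For real $g$ of mean zero, let
\[
\|g\|_y=\Big\langle\Big|\sum_{k\ge1}kg_ke^{ky}e^{ikx}\Big|\Big\rangle .
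\]
By subharmonicity, $\|e^{-s|\partial|}g\|_y=\|g\|_{y-s}\le e^{-s}\|g\|_y$ for $s\ge0$. For $\ell$ as in \eqref{symbol}, put $\ell^y=e^{-y|\partial|}\ell$. Then $\|\ell_{\le K}\|_{1/K}\le C\log(2K)$ and $\|\ell^y\|_{y/2}\le C\log(2/y)$ for $y\le1$.

The following proposition is a quantitative form of the Gaussian limit of \cite{Spohn}. The use of It\^o's formula along the Poisson flow is standard, see e.g.\ \cite{BF}.

\begin{proposition}\label{prop:smooth}
Fix $r$. Let $2/N\le y_0\le1$ and $A\ge1$, and suppose that $\|g_j\|_{y_0}\le A$ for $j=1,\dots,r$. If $\delta=A^2/(Ny_0)$ is sufficiently small, then for arbitrary times $t_1,\dots,t_r$,
\[
\log\E\exp\sum_j\Tr_{t_j}g_j=\sum_j\m(g_j)+\frac{\sigma^2}2+O\big(\delta(\sigma^2+\log N)\big),\qquad\sigma^2=\sum_{j,k}\C_{|t_j-t_k|}(g_j,g_k).
\]
\end{proposition}

\begin{proof}
For $t<\max t_j$, let $d(t)$ be the distance from $t$ to the next $t_j>t$, and put
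\[
f_t=\sum_{t_j>t}e^{-(t_j-t)|\partial|}g_j,\qquad y=\min\{1,y_0+d(t)/2\}.
\]
Then $\|f_t\|_y\le rAe^{-d(t)/2}$. By \eqref{div} and \eqref{Ito}, between the times $t_j$ the drift of $\Tr_tf_t-\m(f_t)$ is
\[
e_1(t)=\frac1NQ(f_t')+\frac2{\beta_*N}\big(\Tr\mathcal Kf_t'-N\langle\mathcal Kf_t'\rangle\big).
\]
Its quadratic variation has rate $\frac4{\beta_*}\langle f_t'^2\rangle+e_2(t)$, where $e_2=\frac4{\beta_*N}(\Tr f_t'^2-N\langle f_t'^2\rangle)$.

On the line $\Im x=-y/2$, the $L^1$ norm of $f_t'$ is at most $2\|f_t\|_y$. On the same line, the sup norm of $f_t'$ and the $L^1$ norm of $\mathcal Kf_t'$ are at most $C\|f_t\|_y/y$. So \eqref{contour} gives
\[
|e_1(t)|+|e_2(t)|\le\frac{CA^2e^{-d(t)/2}}{Ny^2}(1+\Delta_t)^2 .
\]
The coefficient of $(1+\Delta_t)^2$ has integral at most $C\delta$. Let $R=\int(|e_1|+|e_2|)\,dt$. By Jensen's inequality, stationarity and Lemma \ref{lem:local}, $\E e^{2qR}\le N^C$ for $q=c/\delta$.

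We integrate It\^o's formula from $t=-\infty$, where $f_t$ vanishes. Since $\frac4{\beta_*}\int\langle f_t'^2\rangle dt=\sigma^2$, the variable $\mathcal S=\sum_j(\Tr_{t_j}g_j-\m(g_j))$ satisfies
\[
|\mathcal S-\mathcal M|\le R,\qquad |[\mathcal M]-\sigma^2|\le R .
\]
Here $\mathcal M$ is the terminal value of a continuous martingale whose quadratic variation $[\mathcal M]$ is deterministically bounded. Thus $\E e^{\lambda\mathcal M-\lambda^2[\mathcal M]/2}=1$ for all real $\lambda$. Let $p=q/(q-1)\le2$. H\"older's inequality, with $\lambda=p$ and $\lambda=1/p$ respectively, gives
\[
\E e^{\mathcal S}\le e^{p\sigma^2/2}N^{C/q},\qquad 1\le(\E e^{\mathcal S})^{1/p}e^{-\sigma^2/(2p^2)}N^{C/q}.
\]
These two bounds prove the claim.
\end{proof}

\subsection{A rough bound for singular symbols}

Throughout the rest of the paper, $\varepsilon=(\log N)^{10}/N$.

\begin{lemma}\label{lem:rough}
For $\ell$ as in \eqref{symbol} and fixed $q>0$, uniformly in the $\ph_i$,
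\[
\Tr(\ell-\ell^\varepsilon)\le C(1+\Delta)\log\log N,\qquad\E e^{q\Tr(\ell-\ell^\varepsilon)}\le N^{o(1)} .
\]
\end{lemma}

\begin{proof}
By H\"older's inequality we may take $m=1$. Let $\Psi(y)=\sum_j\log(1-e^{-y+i(x_j-\ph)})$ and $S_y=S(e^{-y-i\ph})$. Then $\Tr\ell^y=\Re(\zeta\Psi(y))$ and $\Psi'(y)=S_y$.

Take $y=1/N$. The inequality $|1-e^{ix}|\le e^{y/2}|1-e^{-y+ix}|$ gives $\Re(\Psi(0)-\Psi(y))\le1/2$. For the imaginary part, the function $\psi(u)=\Im\log(1-e^{-u+ix})$ satisfies
\[
\psi'(u)-\psi'(y)=\psi'(u)\frac{\cosh y-\cosh u}{\cosh y-\cos x},\qquad\int_0^y|\psi'|\le\frac\pi2 .
\]
Hence $|\psi(0)-\psi(y)+y\psi'(y)|\le y\sinh y/(\cosh y-\cos x)$. Summing over the points gives $|\Im(\Psi(0)-\Psi(y))|\le1+3|S_y|/N$. As $\Re\zeta\ge0$, we conclude that
\[
\Tr(\ell-\ell^\varepsilon)\le C\left(1+\frac{|S_{1/N}|}N+\int_{1/N}^\varepsilon y|S_y|\frac{dy}y\right).
\]
The first claim follows. By Jensen's inequality and Lemma \ref{lem:local}, the exponential moment in the second claim is at most $\exp(C_q(\log\log N)^2)$.
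\end{proof}

Suppose that $\|g_j\|_{\varepsilon/2}=O(\log N)$ and $\C_0(g_j,g_j)=O(\log N)$, and put $G_j=\ell_j^\varepsilon+g_j$. Combine Lemma \ref{lem:rough} and Proposition \ref{prop:smooth} by H\"older's inequality, with the exponent on the smooth part arbitrarily close to $1$. For arbitrary times this yields
\begin{equation}\label{rough}
\E\exp\sum_j\Tr_{t_j}(\ell_j+g_j)\le N^{o(1)}\exp\Big(\sum_j\m(G_j)+\frac12\sum_{j,k}\C_{|t_j-t_k|}(G_j,G_k)\Big).
\end{equation}
In particular $e^{\Tr\ell}$ is tame.

\section{Symbols with Fisher-Hartwig singularities}\label{sec:FH}

\subsection{Conditioning on the first traces}

For regular $\ell$, define the tame random variables
\[
W_\ell=\frac{e^{\Tr\ell}}{Z_N(\ell)},\qquad W_{\ell,D}=\exp\left(\Tr\ell_{\le D}-\m(\ell_{\le D})-\tfrac12\C_0(\ell_{\le D},\ell_{\le D})\right).
\]

\begin{proposition}\label{prop:cond}
There is an absolute constant $c_1\in(0,1/4)$ such that, for regular $\ell$ and $2\le D\le N^{c_1}$,
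\[
\left|\E[W_\ell\mid\F_D]-W_{\ell,D}\right|\le\eta\,W_{\ell,D}+R,\qquad\eta=o(1)+O\left(\frac{\log D}{\log N}\right),
\]
where $\eta$ is deterministic and $R$ is negligible in every $L^q$. In the circular case with $m=1$, one can take $\eta=O(N^{-c})$ with $c=c(\beta)>0$. The estimates are locally uniform in the $\ph_i$.
\end{proposition}

For $\ell=0$ and $\beta=2$, total variation estimates for the first traces are due to \cite{JL,CJ}. We need multiplicative estimates in the presence of singularities. We obtain them from a change of variables in the spirit of \cite{Joh}, arranged so that it rotates the vector of traces into an independent Gaussian vector, as in the argument of Maurey and Pisier \cite{Pisier}.

\begin{proof}
Let $M=\lfloor N^\kappa\rfloor$ and $c_1=\kappa/4$. Below, $M^C$ denotes a power of $M$ with an absolute exponent. We choose $\kappa$ so small that all these powers are at most $N^{1/100}$.

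\medskip\noindent\textbf{Step 1: moving the singularities.}
Let $I=\{1,\dots,m\}$ in the orthogonal case and $I=\{2,\dots,m\}$ in the circular case. In the circular case we represent $\ell=0$ by $m=1$, $\zeta_1=0$. For $a\in\mathbb R^I$ with $|a|<N^{1/2}$, put $\ph_i^a=\ph_i+a_i/N$ for $i\in I$, and $\ph_i^a=\ph_i$ otherwise. Let $\ell_a$ be $\ell$ with its singularities moved to these points, and set
\[
d\nu=Z_N(\ell)^{-1}e^{\Tr\ell_a}\,d\mu\,da .
\]
The mass of $\nu$ is at most $N^C$. An event of negligible $\mu$-probability has negligible $\nu$-measure, by the Cauchy-Schwarz inequality.

Define $U\in\mathbb R^m$ by $U=a$ in the orthogonal case and $U=(a,\Theta)$ in the circular case. Here $\Theta=\sum_j(x_j-\ph_1-\pi)$, with $x_j\in(\ph_1,\ph_1+2\pi)$. Note that $e^{i\Theta}$ is a constant multiple of the determinant.

Call a real trigonometric polynomial $u$ \emph{admissible} if it is odd (orthogonal case) or if $u(\ph_1)=0$ (circular case). The vector field
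\[
\xi_u=\frac1N\sum_{j\le n}u(\theta_j)\partial_{\theta_j}+\sum_{i\in I}u(\ph_i^a)\partial_{a_i}
\]
moves the eigenangles and the singular points with the same velocity $u/N$, so they do not cross. Its divergence with respect to $\nu$ is
\begin{equation}\label{divnu}
\dv_\nu\xi_u=\frac1N\Big(\dv(u)+\sum_{i=1}^m\Tr\big[(u-u(\ph_i^a))\,\ell_{\zeta_i}'(\cdot-\ph_i^a)\big]+\sum_{i\in I}u'(\ph_i^a)\Big).
\end{equation}
The function in square brackets is a trigonometric polynomial of degree at most $\deg u$. Its mean is $-\langle u'\ell_{\zeta_i}(\cdot-\ph_i^a)\rangle$.

Let $\mathcal T_M$ be the space of real trigonometric polynomials of degree at most $M$ and mean zero, even in the orthogonal case. We give it the inner product $\C_0$, and define a random vector $Y\in\mathcal T_M$ by
\[
\C_0(Y,g)=\Tr g-\m(g)-\C_0(g,\ell),\qquad g\in\mathcal T_M .
\]
For $g\in\mathcal T_M$ let $u_g=\frac2{\beta_*}Hg$, minus its value at $\ph_1$ in the circular case. Then $u_g$ is admissible, $Hu_g=-\frac2{\beta_*}g$, and $-\langle u_g'f\rangle=\C_0(g,f)$.

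For admissible $u$, let $\mathcal Au\in\mathbb R^m$ consist of the values $u(\ph_i)$, $i\in I$, followed in the circular case by $\langle u\rangle$. Put $Ag=\mathcal Au_g$. There are admissible $u^1,\dots,u^m$, with bounded coefficients and frequencies in $\{0\}\cup\pm(M,2M]$, such that $\mathcal Au^i$ is the $i$-th coordinate vector $e_i$. To construct them, take linear combinations of $1$ and $\frac1M\sum_{M<k\le2M}\cos k(x-\ph_i)$ in the circular case, and of $\frac2M\sum_{M<k\le2M}\sin k\ph_i\sin kx$ in the orthogonal case. These sums equal $\delta_{ij}+O(1/M)$ at $\ph_j$.

We work in the region
\[
\mathcal R=\left\{|p_k|<N^{1/10}\text{ for }1\le k\le3M,\quad |a|<N^{1/2}\right\}.
\]
There, up to errors $O(M^CN^{-1/2})$, we may discard $Q/N$, replace each $\frac1N\Tr F$ by $\langle F\rangle$, and replace $\ph_i^a$ by $\ph_i$. By \eqref{div} and \eqref{divnu}, for $|g|\le1$ and up to such errors,
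\begin{equation}\label{meanfield}
\xi_{u_g}Y=g,\quad\xi_{u_g}U=Ag,\quad\dv_\nu\xi_{u_g}=-\C_0(Y,g),\quad\xi_{u^i}Y=0,\quad\xi_{u^i}U=e_i .
\end{equation}
Also $\dv_\nu\xi_{u^i}=O(M^CN^{1/10})$.

\medskip\noindent\textbf{Step 2: the rotation.}
Put $B=U-AY$. For $u=u_g+\sum_is_iu^i$, consider the linear map $(g,s)\mapsto(\xi_uY,\xi_uB)$. By \eqref{meanfield}, its matrix is $\mathrm{Id}+O(M^CN^{-1/2})$ on $\mathcal R$. The entries depend on the configuration only through the $p_k/N$ and $a/N$. So their derivatives along the fields in \eqref{meanfield} are $O(M^C/N)$. Inverting this matrix, we obtain smooth vector fields $\tilde\xi_g$ on $\mathcal R$, linear in $g$, such that
\[
\tilde\xi_gY=g,\qquad\tilde\xi_gB=0,\qquad\dv_\nu\tilde\xi_g=-\C_0(Y,g)+O(M^CN^{-2/5}|g|).
\]
The first two identities are exact.

Let $G\in\mathcal T_M$ be a new variable with the standard Gaussian law $\mathcal G$, and consider the flow of $\tilde\xi_G-Y\cdot\partial_G$. Along it,
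\[
\dot Y=G,\qquad\dot G=-Y,\qquad\dot B=0 .
\]
The divergence with respect to $\nu\otimes\mathcal G$ is $O(M^CN^{-2/5}|G|)$, because the terms $\C_0(Y,G)$ cancel.

Start the flow in the set
\[
E=\left\{|p_k|\le M^2\text{ for }1\le k\le3M,\quad|a|\le N^{1/3},\quad|G|\le M\right\}.
\]
Since $|Y|^2+|G|^2$ is conserved, $|\dot p_k|$ and $|\dot a|$ are at most $M^C$. Hence the flow stays in $\mathcal R$ until time $\pi/2$. All points move with a common smooth velocity field, so the flow also avoids the set where the density of $\nu$ is not smooth. Its time $\pi/2$ map is injective, has Jacobian $1+O(N^{-1/3})$ with respect to $\nu\otimes\mathcal G$, and sends $(Y,G,B)$ to $(G,-Y,B)$.

Let $B_I$ denote the components of $B$ indexed by $I$. By Lemma \ref{lem:local}, the set $\{|B_I|\le N^{1/4}\}\setminus E$ has negligible measure. Let $\phi$ be measurable with $0\le\phi\le1$, and supported where $|B_I|\le N^{1/4}$. Integrating $\phi(Y,B)$ and $\phi(-G,B)$ over the image of $E$ gives the two inequalities in
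\begin{equation}\label{rot}
\int\phi(Y,B)\,d\nu=\left(1+O(N^{-1/3})\right)\iint\phi(G,B)\,d\nu\,d\mathcal G+\text{negligible}.
\end{equation}
This holds uniformly in $\phi$.

\medskip\noindent\textbf{Step 3: averaging over the modes between $D$ and $M$.}
For $G$ standard Gaussian, the variables $HG(\ph_i)$ have covariance matrix $c\log M\cdot\mathrm{Id}+O(1)$. The vector $AG$ is a fixed invertible linear image of them. So $AG$ has covariance $\Sigma_*\log M+O(1)$, with $\Sigma_*$ positive definite. Write $G=G'+G''$, where $G'\in\mathcal T_D$ and $G''\perp\mathcal T_D$, and likewise $Y=Y'+Y''$. Then $AG''$ has covariance $\Sigma_*\log(M/D)+O(1)$.

On the right of \eqref{rot}, $U$ is replaced by $B+AG'+AG''$. In the circular case, the last component of $AG''$ has conditional variance at least $c\log N$ given the other components. Modulo $2\pi$, its conditional density is therefore $\frac1{2\pi}(1+O(N^{-c}))$.

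Let $F$ be the image under $B_I$ of $\nu$ restricted to $\{|B_I|\le N^{1/4}\}$. Let $\mathfrak n$ and $\mathfrak n''$ be the Gaussian densities of $(AG)_I$ and $(AG'')_I$. For $0\le\psi\le1$ supported in $|a|\le N^{1/5}$, \eqref{rot} gives, up to a negligible error,
\begin{multline}\label{joint}
\int\psi(Y',a,e^{i\Theta})\,d\nu\\=(1+O(N^{-c}))\iiint\psi(G',a,\omega)\,(F*\mathfrak n'')\big(a-(AG')_I\big)\,d\mathcal G\,da\,d\omega .
\end{multline}
Here $d\omega$ is the uniform probability measure on the unit circle, and this variable is absent in the orthogonal case. If $I$ is empty, then $a$ is absent and the factor $F*\mathfrak n''$ equals $1$.

Suppose that $I$ is not empty. We claim that $F*\mathfrak n''=1+O(\eta)$ on $\{|a|\le N^{1/6}\}$. Apply \eqref{joint} to functions of $a$ alone. The left side has density $Z_N(\ell_a)/Z_N(\ell)$, which is $1+o(1)$ by \eqref{regular}. The right side has density $F*\mathfrak n$, whose gradient is at most $N^C$. Testing on polynomially small cubes gives $F*\mathfrak n=1+o(1)$ on $\{|a|\le N^{1/5}/2\}$.

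The covariance of $\mathfrak n''$ is smaller than that of $\mathfrak n$ by a relative amount $O(\log D/\log N)$, which is at most $1/3$. Comparing the two Gaussian densities gives the pointwise bound
\[
|\mathfrak n''-\mathfrak n|\le C\frac{\log D}{\log N}\,\mathfrak n*\mathfrak n .
\]
Since $F*\mathfrak n*\mathfrak n\le2$ on $\{|a|\le N^{1/6}\}$, the claim follows. In \eqref{joint}, the event $|(AG')_I|>N^{1/6}/2$ contributes a negligible amount.

\medskip\noindent\textbf{Step 4: conclusion.}
In \eqref{joint}, take a function of $(Y',e^{i\Theta})$ times the indicator of $\{|a|\le N^{-b}\}$, and divide by the volume of this ball. We have $\|\ell_a-\ell\|_{L^2(\mathbb T)}\le C|a|^{1/2}$. The bound on the mean density and tameness then give $\E|e^{\Tr\ell_a}-e^{\Tr\ell}|\le N^C|a|^{1/2}$. As $b$ is arbitrary, we may set $a=0$.

Let $\mathcal G_0$ be the law under which $(\Tr g)_{g\in\mathcal T_D}$ is Gaussian with mean $\m$ and covariance $\C_0$. In the circular case, we also let the determinant be independent and uniform under $\mathcal G_0$. Shifting the mean by $\C_0(\cdot,\ell)$ multiplies $\mathcal G_0$ by $W_{\ell,D}$. We have thus proved that, uniformly over $\F_D$-measurable $0\le\psi\le1$,
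\begin{equation}\label{compare}
\E[W_\ell\psi]=(1+O(\eta))\int\psi\,W_{\ell,D}\,d\mathcal G_0+\text{negligible},
\end{equation}
with $\eta=O(N^{-c})$ if $I$ is empty.

Now use \eqref{compare} for the zero symbol, with test function $\psi\min\{N^{-b}W_{\ell,D},1\}$ and $b$ arbitrarily large. The variable $W_{\ell,D}$ is tame under both $\mu$ and $\mathcal G_0$, so the truncation costs at most $N^{C-b}$. It follows that
\[
\E[W_\ell\psi]=(1+O(\eta))\,\E[W_{\ell,D}\psi]+\text{negligible}.
\]
Take for $\psi$ the indicators of the events $\pm(\E[W_\ell\mid\F_D]-W_{\ell,D})>C\eta W_{\ell,D}$. This proves the proposition with $R$ negligible in $L^1$. Since $R$ can be chosen tame, it is negligible in every $L^q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:FH}}

\begin{proposition}\label{prop:replace}
Let $\ell_j$ and $\tau$ be as in Theorem \ref{thm:FH}, with $(\log N)^2/\tau\le D\le N^{c_1}$. Let $\Phi_j\ge0$ be tame and $\F_D$-measurable. Then, with $\eta$ as in Proposition \ref{prop:cond},
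\[
\E\prod_j(W_{\ell_j}\Phi_j)(t_j)=(1+O(\eta))\,\E\prod_j(W_{\ell_j,D}\Phi_j)(t_j)+\text{\rm negligible}.
\]
\end{proposition}

\begin{proof}
We replace the factors one at a time. By the Markov property and reversibility, the average equals $\E[W_{\ell_j}\Phi_jF_-F_+]$. Here $F_-$ and $F_+$ are the conditional expectations of the earlier and the later factors, given the configuration at time $t_j$. Each is either $1$ or of the form $e^{s\mathcal L}F$, with $s\ge\tau$ and $F\ge0$ tame.

Since $e^{-\tau D/2}$ is negligible, Proposition \ref{prop:memory} shows that $F_\pm-\E[F_\pm\mid\F_D]$ is negligible in $L^2$, hence in every $L^q$. After replacing $F_\pm$ by $\E[F_\pm\mid\F_D]$, the weight $W_{\ell_j}$ is integrated against a non-negative, tame, $\F_D$-measurable function. Proposition \ref{prop:cond} allows us to replace it by $W_{\ell_j,D}$. We then restore $F_\pm$.
\end{proof}

To prove Theorem \ref{thm:FH}, take $D=\lceil(\log N)^2/\tau\rceil$. Then $\eta=o(1)$ in the first statement of the theorem, and $\eta=O(N^{-c})$ in the second. By analyticity, $\Tr(V_j-V_{j,\le D})$ is deterministically negligible. Apply Proposition \ref{prop:replace} with $\Phi_j=\exp\Tr V_{j,\le D}$. Evaluate the result by Proposition \ref{prop:smooth}, with $g_j=h_{j,\le D}$, $y_0=1/D$ and $A=O(\log N)$. The error in that proposition is $O(N^{-1/2})$.

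The terms $\m(\ell_{j,\le D})+\frac12\C_0(\ell_{j,\le D},\ell_{j,\le D})$ cancel against the normalization of $W_{\ell_j,D}$. In all remaining terms, removing the truncation has a negligible effect. The resulting main term is bounded below by a negative power of $N$, so it absorbs the additive error. This gives \eqref{main}.

\section{Liouville quantum gravity and global rigidity}\label{sec:LQG}

\subsection{Proof of Theorem \ref{thm:LQG}}

We use the truncated second moment method of \cite{Ber}; see \cite{LOS,CFLW} for earlier applications to random matrices. Assume $\zeta\neq0$, and fix $f\in C_c(\Omega)$ with $f\ge0$. It suffices to show that $\varrho_N(f)\to\varrho(f)$ in distribution.

For $z=(t,\ph)$ and $\ell=\ell_\zeta(\cdot-\ph)$, write
\[
W_z=W_\ell(t),\qquad W_{K,z}=W_{\ell,K}(t),\qquad X_L(z)=\Tr_t\ell_{\le L}-\m(\ell_{\le L}).
\]
Let $\mathsf C_L(z,z')=\E\,\mathsf X_L(z)\mathsf X_L(z')$, let $\mathsf C$ be its limit as $L\to\infty$, and let $d=|z-z'|$. On the support of $f$ we have $\m(\ell_{\le L})=O(1)$ and
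\begin{equation}\label{cov}
\mathsf C_L(z,z')=\gamma^2\log\min\{L,1/d\}+O(1).
\end{equation}
The same estimates hold with $\ell^\varepsilon$ in place of a truncation at $1/\varepsilon$. For two different cutoffs, \eqref{cov} holds with the smaller one.

Let $\varrho_N^K(f)=\int fW_{K,z}\,dz$, with $K$ fixed. By Proposition \ref{prop:smooth}, the finite-dimensional distributions of $X_K$ converge to those of $\mathsf X_K$. Moreover $\E|W_{K,z}-W_{K,z'}|^2$ converges uniformly to a continuous function that vanishes on the diagonal. Approximation by Riemann sums shows that $\varrho_N^K(f)\to\varrho^K(f)$ in distribution. It remains to prove that, for $K$ running through the powers of $2$,
\begin{equation}\label{goal}
\lim_{K\to\infty}\limsup_{N\to\infty}\E|\varrho_N(f)-\varrho_N^K(f)|=0 .
\end{equation}

Since $\gamma<2$, we can fix $\alpha\in(1,2)$ such that $\gamma^2\big(1-\frac12(2-\alpha)^2\big)<2$. From now on $L_0$ and $L$ are powers of $2$, with $L_0$ large and $L_0\le L\le1/\varepsilon$. Define the events
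\[
A_L(z)=\{X_L(z)>\alpha\gamma^2\log L\},\qquad E_z=\bigcap_{L_0\le L\le1/\varepsilon}A_L(z)^c,\qquad E_z^K=\bigcap_{L_0\le L\le K}A_L(z)^c .
\]

\begin{lemma}\label{lem:barrier}
There is $c\in(0,1)$ such that the following bounds hold on the support of $f$ for large $N$, with constants independent of $K$.
\begin{enumerate}
\item[(a)] $\E[W_z1_{A_L(z)}]\le CL^{-c}$. The same holds for $W_{K,z}$ if $L\le K$.
\item[(b)] If $|t-t'|\ge\delta>0$, then $\E[W_zW_{K,z'}1_{A_L(z)}]\le C_\delta L^{-c}$.
\item[(c)] $\E[W_{K,z}W_{K,z'}1_{E_z^K}]\le C_{L_0}d^{c-2}$ and $\E[W_zW_{z'}1_{E_z}]\le N^{o(1)}d^{c-2}$. In the last bound, $N^{o(1)}$ can be replaced by $C_{L_0}$ if $|t-t'|\ge N^{-c_1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We bound each indicator by $\exp(\lambda(X_L(z)-\alpha\gamma^2\log L))$, with $\lambda$ of the appropriate sign, and compare with the corresponding Gaussian exponential moment. There are three situations.
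\begin{itemize}
\item If no singular weight is present, Proposition \ref{prop:smooth} gives the Gaussian value up to a constant factor.
\item If $L\le D=\lfloor N^{c_1}\rfloor$ and the times are at least $N^{-c_1/2}$ apart, Propositions \ref{prop:replace} and \ref{prop:smooth} do the same.
\item In all cases, \eqref{rough} and \eqref{regular} bound the moment by the Gaussian value times $N^{o(1)}$.
\end{itemize}

For (a) and (b), take $\lambda=\alpha-1$. By \eqref{cov}, the Gaussian value is at most a constant times $L^{-\gamma^2(\alpha-1)^2/2}$. For $L>D$, the factor $N^{o(1)}$ is absorbed by decreasing $c$.

For (c), take $\lambda=0$ if $d\ge1/L_0$. Otherwise, let $L$ be the largest scale occurring in $E_z$ or $E_z^K$ with $L\le1/d$, and take $\lambda=\alpha-2$. By \eqref{cov}, the Gaussian value is at most
\[
CL^{\gamma^2(1+2\lambda+\lambda^2/2-\alpha\lambda)}=CL^{\gamma^2(1-(2-\alpha)^2/2)}\le Cd^{c-2}.
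\]
If $|t-t'|\ge N^{-c_1/2}$, then $L\le D$, so only a constant is lost.
\end{proof}

Let $J=\int fW_z1_{E_z}dz$ and $J_K=\int fW_{K,z}1_{E_z^K}dz$. By (a),
\[
\E|\varrho_N(f)-J|+\E|\varrho_N^K(f)-J_K|\le CL_0^{-c}.
\]
We expand $\E(J-J_K)^2$ as an integral over pairs $(z,z')$, and split it at $|t-t'|=\delta$.

On $\{|t-t'|\le\delta\}$ we discard the cross term, which is negative. By (c), the other two terms contribute at most $C_{L_0}\delta^c+N^{o(1)-cc_1/2}$.

On $\{|t-t'|>\delta\}$, we replace $E_z$ and $E_{z'}$ by the larger events $E_z^K$ and $E_{z'}^K$. This increases the first term. By (b), it changes the cross term by at most $C_\delta K^{-c}$. The three terms are now integrals of the same event $E_z^K\cap E_{z'}^K$, against the weights
\[
W_zW_{z'},\qquad W_zW_{K,z'},\qquad W_{K,z}W_{K,z'} .
\]
Apply Theorem \ref{thm:FH} and Proposition \ref{prop:smooth} with trigonometric polynomials of degree at most $K$ as smooth parts. They show that the total masses of these weights tend to $e^{\mathsf C(z,z')}$, $e^{\mathsf C_K(z,z')}$ and $e^{\mathsf C_K(z,z')}$. They also show that, under each of the three normalized weights, the vector $(X_L(z),X_L(z'))_{L\le K}$ has the same Gaussian limit. Indeed, the modes above $K$ are orthogonal to the lower ones, so they do not affect the limiting mean.

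The integrand therefore has upper limit at most $|e^{\mathsf C(z,z')}-e^{\mathsf C_K(z,z')}|+C_\delta K^{-c}$, and it is bounded by $C_\delta$. On $\{|t-t'|>\delta\}$, $\mathsf C_K\to\mathsf C$ uniformly as $K\to\infty$. Altogether,
\[
\limsup_{K\to\infty}\limsup_{N\to\infty}\E|\varrho_N(f)-\varrho_N^K(f)|\le CL_0^{-c}+C_{L_0}\delta^{c/2}.
\]
Letting $\delta\to0$ and then $L_0\to\infty$ proves \eqref{goal}, and hence Theorem \ref{thm:LQG}.

\subsection{Proof of Theorem \ref{thm:rig}}

\emph{Lower bound in \eqref{max}.}
Let $0<s<2\sqrt\beta$ and $\kappa'>0$, and let $W_z$ correspond to the exponent $s\zeta$. By \eqref{regular}, for $\lambda\in(0,s)$ and uniformly on $\Omega_0$,
\[
\E\left[W_z1_{\{X(z)<(s/\beta-\kappa')\log N\}}\right]\le N^{\lambda(s/\beta-\kappa')}\frac{\E e^{(s-\lambda)X(z)}}{\E e^{sX(z)}}=N^{\lambda^2/(2\beta)-\lambda\kappa'+o(1)} .
\]
For small $\lambda$ this tends to $0$. So the points of $\Omega_0$ where $X<(s/\beta-\kappa')\log N$ carry vanishing $\varrho_N$-mass. By Theorem \ref{thm:LQG}, the total mass of $\Omega_0$ is bounded away from $0$ in probability. Hence $\sup_{\Omega_0}X\ge(s/\beta-\kappa')\log N$ with probability tending to $1$. Now let $s\to2\sqrt\beta$ and $\kappa'\to0$.

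\medskip\noindent
\emph{Upper bound in \eqref{max}.}
Let $X^\varepsilon(z)=\Tr_t\ell_\zeta^\varepsilon(\cdot-\ph)$. Consider the processes $X^\varepsilon$ and $S_t(w)$, for $|w|\le e^{-1/N}$. By \eqref{Ito}, their drifts and quadratic variation rates are deterministically bounded by $N^C$, and so are their derivatives in $\ph$ and $w$. For large $b$, they therefore oscillate by at most $1$ on every cell of a grid of mesh $N^{-b}$, outside an event of negligible probability.

Lemma \ref{lem:local} and a union bound now give $\sup_t\Delta_t=O(\sqrt{\log N})$ on bounded time intervals, with probability tending to $1$. By Lemma \ref{lem:rough}, $X\le X^\varepsilon+o(\log N)$ on $\Omega_0$.

If $|z-z'|\le2\varepsilon$, then $X^\varepsilon(z)-X^\varepsilon(z')$ has Gaussian mean and variance $O(1)$. Apply Proposition \ref{prop:smooth} to this difference multiplied by $\sqrt{\log N}$. A union bound shows that passing from the fine grid to a grid of mesh $\varepsilon$ changes the maximum by $O(\sqrt{\log N})$.

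The coarse grid has $O(N^2)$ points. At each of them, the Gaussian mean of $X^\varepsilon$ is $O(1)$ and its Gaussian variance is at most $\frac1\beta\log N+O(1)$. Proposition \ref{prop:smooth} and Chernoff's bound give, for each $\kappa'>0$,
\[
\mathbb P\left(X^\varepsilon(z)>\Big(\frac2{\sqrt\beta}+\kappa'\Big)\log N\right)\le N^{-2-c}.
\]
This proves \eqref{max}.

\medskip\noindent
\emph{Rigidity.}
In the orthogonal case with $\zeta=\pm i$, the function $\ell_\zeta$ is bounded. Also, the second line of \eqref{inter} with $\zeta'=\zeta$ is bounded above. So the bounds on the mean and variance used above hold for all $\ph\in[0,\pi]$. In both cases we conclude that
\[
\frac1{\log N}\sup_{0\le t\le1}\sup_\ph|\Im\log\Lambda_t(\ph)|\to\frac2{\sqrt\beta}.
\]
The function $\Im\log\Lambda_t$ is linear between eigenangles and jumps by $\pi$ at each of them. Just to the left of $\theta_k$, it equals
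\[
-n\left(\theta_k-\frac{\pi k}n\right)+O(1)\qquad\text{or}\qquad-\frac N2\left(\theta_k-\bar\theta-\frac{(2k-N-1)\pi}N\right)+O(1),
\]
in the orthogonal and the circular case respectively. The two rigidity statements follow.

\end{document}
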